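# Generation by divisors in the quantum cohomology of cyclic quiver varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the generation conjecture of Maulik and Oblomkov: divisors generate the equivariant quantum cohomology of the Hilbert scheme of points on a resolved type A surface singularity. The characteristic polynomial of quantum multiplication is in fact irreducible, and the same holds for the Hilbert schemes of all the stacky resolutions of Bertsch and Wye. We then answer the corresponding question of Maulik and Okounkov for every Nakajima variety of a cyclic quiver. Divisors generate except in one explicit family of instanton moduli spaces, where we compute the defect. In particular, that question has a negative answer in general.

## 1. Introduction

Fix $\ell\ge2$ and let $S$ be the minimal resolution of the $A_{\ell-1}$ singularity. In 2008, Maulik and Oblomkov computed quantum multiplication by divisors on $\operatorname{Hilb}^n(S)$ and made the following conjecture ([MOb, §6]; see also [M, §4.5]).

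**Generation conjecture.** *These operators have one-dimensional joint eigenspaces.*

Equivalently, divisors generate the localized equivariant quantum cohomology ring. Maulik and Okounkov asked whether the same holds for every Nakajima quiver variety [MO, Question 1].

**Previous results.** The statement is known for $\operatorname{Hilb}^n(\mathbb C^2)$ [OP], and more generally for framed sheaves on $\mathbb P^2$ [MO, Theorem 1.3.3]. These form the case $\ell=1$. For $\ell\ge2$, partial evidence is given in [MOb], and Cheong [C] treats $n=\ell=2$. I know of no earlier proof of the conjecture for any $\ell\ge2$, and of no earlier counterexample to the question.

**New results.** Let $X=\mathfrak M_\theta(v,w)$ be a nonempty Nakajima variety of the cyclic quiver with vertices $\mathbb Z/\ell$, with $\theta$ generic. Dimension vectors lie in $\bigoplus\mathbb Z\alpha_i$, and $\delta=\sum\alpha_i$. The dual basis is denoted $\Lambda_i$. For $\lambda=\sum\lambda_i\Lambda_i$, put
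$$c_1(\lambda)=\sum\lambda_ic_1(\mathcal V_i),\qquad \chi_X=\det\bigl(E-c_1(\lambda)*\bigr),$$
where the $\mathcal V_i$ are the tautological bundles. The equivariant parameters, the Kähler parameters $q$ and the $\lambda_i$ are indeterminates. The joint spectrum is simple exactly when $\chi_X$ has distinct roots.

For $K\subseteq\{1,\dots,\ell-1\}$, let $S\to S_K$ contract the exceptional curves indexed by $K$, and let $\mathscr S_K$ be the orbifold resolution of $S_K$. Bertsch and Wye [BW, Theorem 3] prove that every $\operatorname{Hilb}^n(\mathscr S_K)$ is $\mathfrak M_\theta(n\delta,\Lambda_0)$ for a suitable chamber of $\theta$. The case $K=\emptyset$ is Kuznetsov's description of $\operatorname{Hilb}^n(S)$ [K].

**Theorem A.** *Let $X=\mathfrak M_\theta(n\delta,\Lambda_0)$, for example $\operatorname{Hilb}^n(S)$ or any $\operatorname{Hilb}^n(\mathscr S_K)$.*

1. *The polynomial $\chi_X$ is irreducible over $\mathbb C(t_1,t_2,q,\lambda)$. In particular, the generation conjecture holds for all $n$ and $\ell$.*
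2. *Let $\mu\in\mathbb C^\ell$. The single operator $c_1(\mu)*$ has simple spectrum if $n\ge2$ and $(\mu,\delta)\ne0$, or if $n=1$ and $\mu\notin\mathbb C\Lambda_0$.*

This removes the hypothesis from three conditional results: the determination of the genus zero theory of $\operatorname{Hilb}^n(S)$ [MOb, Corollary 6.4], the full Gromov–Witten/Hilbert correspondence for $S$ [M, §4.5], and the crepant resolution correspondence between $[\operatorname{Sym}^nS]$ and $\operatorname{Hilb}^n(S)$ [C, §6].

Call $(v,w)$ *exceptional* if
$$w=N\Lambda_c,\qquad v=Nv^\circ+n\delta,\qquad 2\le n\le\min(\ell,N),$$
where $\mathfrak M_\theta(v^\circ,\Lambda_c)$ is a point. Equivalently, $v^\circ$ is the dimension vector of an $\ell$-core, for instance $v^\circ=0$.

**Theorem B.** *Divisors have simple joint spectrum on the quantum cohomology of $\mathfrak M_\theta(v,w)$ if and only if $(v,w)$ is not exceptional. In the exceptional case there are exactly $\binom\ell n\binom Nn$ multiple joint eigenvalues, each of multiplicity $n!$.*

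**Method.** By [BW], the Hilbert schemes attached to all the partial resolutions belong to one variation of GIT quotient. We move the problem between chambers. We then study $\operatorname{Hilb}^n(S)$ one partial resolution at a time, keeping only the curves contracted in $\operatorname{Sym}^n(S_K)$, first for $K=\emptyset$ and then for $|K|=1$.

The new ingredient is a trace argument. The sum of the roots of any factor of $\chi_X$ is polynomial in the equivariant parameters. Comparing two specializations of this sum forces the factor to be all of $\chi_X$.

Types D and E are not treated here.

## 2. Results used from the literature

Write $w=\Lambda_{c_1}+\dots+\Lambda_{c_N}$. The torus $T$ has weights $t_1,t_2$ on the arrows and $a_1,\dots,a_N$ on the framing. Put $\hbar=t_1+t_2$. The fixed points of $T$, and even of $\ker\hbar$, are isolated.

We write $\theta=+$ for the chamber in which all $\theta_i>0$. There the fixed points are tuples of partitions $p=(b_1,\dots,b_N)$, and a box of $b_j$ has colour $c_j+\operatorname{ct}(\square)$, where $\operatorname{ct}$ is the content.

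**Idempotents.** The quantum product is defined over $H_T^*(\mathrm{pt})$, and its quantum corrections are divisible by $\hbar$. By Hensel's lemma, the classical idempotent of a fixed point $p$ lifts to a quantum idempotent, which is a power series in $q$. We denote its joint eigenvalue by $E_p=E_p(\lambda)$. We use three consequences.

* The lift and $E_p$ are regular at all equivariant parameters where the classical ring is semisimple.
* Modulo $\hbar$, the lift is the classical idempotent.
* Any joint eigenvector that reduces at $q=0$ to a nonzero multiple of $[p]$ has eigenvalue $E_p$. To see this, expand it in the idempotents.

**Yangian formulas.** Put $H(w)=\bigoplus_vH_T^*(\mathfrak M_\theta(v,w))_{\rm loc}$. For the cyclic quiver, the Lie algebra of [MO] acts on $H(w)$ through $\widehat{\mathfrak{gl}}_\ell$ ([MO, §4.3]; see also [BD]). Its root spaces have dual bases $e^k_\alpha,e^k_{-\alpha}$ such that $e_\alpha^k$ adds $\alpha$ to $v$ and
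$$[e^k_{-\alpha},e^{k'}_\alpha]=\delta_{kk'}\,(w-\mathsf Cv,\alpha).\tag{1}$$
Here $\mathsf C$ is the affine Cartan matrix. Put
$$C_\alpha=\sum_ke^k_\alpha e^k_{-\alpha},\qquad \Omega_\alpha=\sum_ke^k_{-\alpha}\otimes e^k_\alpha .$$
We use the following four facts. Sign conventions for the parameters do not affect our arguments.

**(Q1)** [MO, Theorem 1.3.2]. Up to signs of the $q_i$ and addition of a scalar, $c_1(\lambda)*$ equals
$$M_\lambda=c_1(\lambda)\cup{}-\hbar\sum_{\theta\cdot\alpha>0}(\lambda,\alpha)\frac{q^\alpha}{1-q^\alpha}C_\alpha .$$

**(Q2)** [MO, §10.1]. Stable envelopes identify $H(w+w')$ with the tensor product module $H(w)\otimes H(w')$. Cup product by $c_1(\lambda)$ becomes
$$c_1(\lambda)\otimes1+1\otimes c_1(\lambda)-\hbar\sum_{\theta\cdot\alpha>0}(\lambda,\alpha)\Omega_\alpha .$$

**(Q3)** [MO, Chapter 3 and §4.3]. Let $\theta=+$ and $w=N\Lambda_0$. The stable basis $|p\rangle=\bigotimes_j|b_j\rangle$ for $\ker\hbar$ is, modulo $\hbar$, a rescaling of the fixed point basis. In this basis, $c_1(\lambda)\cup$ is $\hbar$ times a matrix independent of the equivariant parameters, plus the diagonal matrix with entries
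$$d_p=\sum_j\sum_{\square\in b_j}\lambda_{\operatorname{ct}(\square)}\bigl(a_j+t\operatorname{ct}(\square)\bigr),\qquad t=\pm t_1.\tag{2}$$

Moreover, $H(\Lambda_0)$ is the fermionic Fock module. Identify a partition $\nu$ with its set of beads $\{\nu_k-k+1\}_{k\ge1}\subset\mathbb Z$. For $x>x'$, put
$$\alpha(x,x')=\alpha_{x'}+\dots+\alpha_{x-1}=-\alpha(x',x).$$
The root vectors of weight $\alpha(x,x')$ are the sums over $k\in\mathbb Z$ of the operators moving a bead from $x'+k\ell$ to $x+k\ell$, with the usual signs. The dual root vector is the transpose.

**(Q4)** [MO, Theorem 1.3.1 and §4.7]. Let $\theta=+$. The $R$-matrices are rational in $u$, with $R(\infty)=1$. The transfer matrices
$$\mathsf T_c(u)=\operatorname{tr}_{H(\Lambda_c)}(q^v\otimes1)\,R_{0N}(u-a_N)\cdots R_{01}(u-a_1)$$
are power series in $q$ that commute with $M_\lambda$. At $q=0$ they are the vacuum matrix elements of $R$. These are cup products by generating functions for the Chern classes of the $\mathcal V_c$, so their eigenvalues separate the fixed points.

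**Changing the chamber.** The next lemma is the flop covariance noted in [MO, §1.3.2]. We include a proof.

**Lemma 2.1.** *Up to conjugation and addition of scalars, the operators $M_\lambda$ do not depend on $\theta$.*

*Proof.* Flops identify the spaces $H(w)$ for $\theta$ and for $+$, compatibly with stable envelopes, and hence with $R$-matrices and the Lie algebra action [MO, §4.10]. By (Q1), modulo scalars, $M_\lambda^\theta-M^+_\lambda$ equals
$$\xi=c_1^\theta(\lambda)\cup{}-c_1^+(\lambda)\cup{}-\hbar\sum_{\alpha>0,\ \theta\cdot\alpha<0}(\lambda,\alpha)C_\alpha .$$
By (Q2), the cross terms cancel, so $\xi$ acts on a tensor product, in either order, by $\xi\otimes1+1\otimes\xi$. This operator therefore commutes with $R$, and so $\xi$ commutes with the vacuum matrix elements of $R$.

By (Q4), $\xi$ is then diagonal in the fixed point basis. Thus it is cup product by $\xi(1)\in H^2_T$. A flop preserves $1$ and the nonequivariant class $c_1(\lambda)$, so $\xi(1)$ vanishes nonequivariantly. Hence $\xi$ is a scalar. ∎

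The reflection isomorphisms [Mf, N] are $T$-equivariant. They act on $\lambda$ and on $w-\mathsf Cv$ through the affine Weyl group, which fixes $\delta$. We may therefore change the chamber, rotate the quiver and apply the Weyl group freely.

## 3. The plane

Let $\mathbb C^2$ have tangent weights $y_1,y_2$, with $\hbar=y_1+y_2$. The cohomology of $\operatorname{Hilb}^m(\mathbb C^2)$ is the degree $m$ part $\mathcal F_m$ of the polynomial ring in variables $x_k$ of degree $k$. Put
$$\partial_k=k\frac{\partial}{\partial x_k},\qquad \mathsf N_k=x_k\partial_k,\qquad \psi_k=\frac{kz^k}{z^k-1}-\frac z{z-1}.$$
We have $\psi_1=0$. The $\psi_k$ with $k\ge2$ are linearly independent, as their poles show.

By [OP, Theorem 1], with $z=-q$, quantum multiplication by $D=c_1(\mathcal O^{[m]})$ is
$$B_m=\hbar\sum_k\Bigl(\psi_k-\frac{k-1}2\Bigr)\mathsf N_k+\frac12\sum_{k,l}\bigl(y_1y_2\,x_kx_l\partial_{k+l}-x_{k+l}\partial_k\partial_l\bigr).$$
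In the power sums $\mathsf p_k=y_2x_k$, the fixed point classes are multiples of Jack polynomials with parameter $-y_2/y_1$. These become Schur functions at $\hbar=0$ and monomial symmetric functions at $y_1=0$.

For $\nu\vdash m$, let $\mathcal E_\nu$ be the corresponding eigenvalue of $B_m$, and put
$$f_\nu=(\mathcal E_\nu-\mathcal E_\nu|_{z=0})/\hbar .$$
The coefficients of this series in $z$ are rational functions of $y_1/y_2$.

**Lemma 3.1.**

1. *The coefficients of $f_\nu$ are regular on $\mathbb P^1$ away from $y_1/y_2\in\mathbb Q_{>0}$.*
2. *At $\hbar=0$ we have $f_\nu=\sum_kh_k(\nu)\psi_k$, where $h_k(\nu)$ is the number of hooks of length $k$.*
3. *At $y_1=0$ we have $f_\nu=\sum_kk\operatorname{mult}_k(\kappa_\nu)\psi_k$, for some partition $\kappa_\nu$ from which $\nu$ is obtained by merging parts (possibly none).*

*Proof.* (1) If $y_1/y_2\notin\mathbb Q_{>0}$, the boxes $(i,j)$ with a given weight $iy_1+jy_2$ form a chain in the product order. A partition is therefore determined by the multiset of weights of its boxes. So tautological classes separate the fixed points, and the classical ring is semisimple there. Now apply the remarks on idempotents in §2.

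(2) Modulo $\hbar$, the eigenvectors are Schur functions. Hence $f_\nu$ is the diagonal entry of $\sum\psi_k\mathsf N_k$ in the Schur basis. By the Murnaghan–Nakayama rule, the diagonal entry of $\mathsf N_k=\mathsf p_k\mathsf p_k^\perp$ counts the removable rim hooks of length $k$.

(3) At $y_1=0$, the operator $B_m$ sends $\mathsf p_\kappa$ to a multiple of itself plus terms obtained by merging parts. Its diagonal entries
$$\hbar\sum_kk\operatorname{mult}_k(\kappa)\Bigl(\psi_k-\frac{k-1}2\Bigr)$$
are pairwise distinct. The idempotent of $\nu$ has one of these as its eigenvalue, say for $\kappa=\kappa_\nu$. It then lies in the span of $\mathsf p_\kappa$ and its mergers. At $z=0$ it is a nonzero multiple of the monomial symmetric function of $\nu$, in which $\mathsf p_\nu$ occurs. ∎

Set $(y_1,y_2)=(y,1-y)$, so that $\hbar=0$ corresponds to $y=\infty$. Let $\Bbbk$ be the algebraically closed field of Puiseux series in $z$. Every point of $\mathbb P^1(\Bbbk)$ has a reduction in $\mathbb P^1(\mathbb C)$ at $z=0$.

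**Proposition 3.2.** *The characteristic polynomial of $B_m$ is irreducible over $\Bbbk(y)$. Its splitting field is ramified only at points whose reduction lies in the real interval $(0,1)$.*

*Proof.* We may assume $m\ge2$. Let $\prod_{\nu\in O}(E-\mathcal E_\nu)$ be a factor over $\Bbbk(y)$, with $O\neq\emptyset$. By Gauss's lemma, its coefficients lie in $\Bbbk[y]$. So each $z$-coefficient of $\sum_{\nu\in O}f_\nu$ is a polynomial in $y$. It is regular at $\infty$ by Lemma 3.1(1), and hence constant.

Comparing the values at $y=\infty$ and $y=0$ gives
$$\sum_{\nu\in O}h_k(\nu)=k\sum_{\nu\in O}\operatorname{mult}_k(\kappa_\nu)\qquad(k\ge2).$$
(For the set of all partitions, this is an identity of Bessenrodt [B] and Bacher–Manivel [BM].)

Let $k$ be the largest hook length occurring in $O$. The left side is positive, so some $\kappa_\nu$ with $\nu\in O$ has a part $k$. Then $\nu$ has a part at least $k$, and has no hook longer than $k$. This forces $\nu=(m)$. Thus every nonempty $O$ that defines a factor contains $(m)$. The complement of $O$ also defines a factor, so it is empty.

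Now let $y_0\in\mathbb P^1(\Bbbk)$ have reduction $\bar y_0\notin(0,1)$. Let $\zeta$ be the local coordinate $y-\bar y_0$, or $1/y$ if $\bar y_0=\infty$. By Lemma 3.1(1), $f_\nu\in\mathbb C[[\zeta,z]]$. Since $\zeta(y_0)$ has positive valuation, the substitution $\zeta=\zeta(y_0)+\zeta'$ maps this ring to $\Bbbk[[\zeta']]$. So the polynomial splits over the completion of $\Bbbk(y)$ at $y_0$, and $y_0$ is unramified. ∎

## 4. Proof of Theorem A

By Lemma 2.1 we may take $X=\operatorname{Hilb}^n(S)$. Normalize $\hbar=1$ and put $y=\ell t_1$. Monic factors of $\chi_X$ are polynomial in $t_1,t_2$, so it suffices to prove irreducibility after this normalization.

The fixed points $o_1,\dots,o_\ell$ of $S$ have tangent weights $(y-r+1,\ r-y)$ at $o_r$. The second weight is tangent to the exceptional curve $\alpha_r$ joining $o_r$ to $o_{r+1}$. Put $\alpha_{ij}=\alpha_i+\dots+\alpha_{j-1}$.

Let $\omega_r$ be the divisors on $S$ dual to the $\alpha_r$, and let $D_r$ be the induced divisors on $X$. Nonequivariantly, $c_1(\mathcal V_0)=D$ and $c_1(\mathcal V_r)=D+D_r$ [Z, §2.4]. So the coefficient of $D$ in $c_1(\mu)$ is $(\mu,\delta)$.

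The formula of Maulik and Oblomkov [MOb, §2] is
$$D*=D\cup{}+\hbar z\partial_z\Theta,\qquad D_r*=D_r\cup{}+\hbar s_r\partial_{s_r}\Theta,$$
$$\Theta=\sum_{k\geq1}\mathsf N_k\log\frac{1-z^k}{1-z}+\sum_{i<j}\sum_{k\in\mathbb Z}C_{ij,k}\log(1-z^ks_i\cdots s_{j-1}).$$
Here $\mathsf N_k$ multiplies a Nakajima monomial by $k$ times its number of parts equal to $k$. The operator $C_{ij,k}={:}e_{ji}(k)e_{ij}(-k){:}$ acts in the basic representation of $\widehat{\mathfrak{gl}}_\ell$.

The Nakajima operators satisfy $[\mathfrak p_k(\gamma),\mathfrak p_{-k}(\gamma')]=-k\int_S\gamma\gamma'$. The Frenkel–Kac vertex operators [FK] give
$$\sum_kC_{ij,k}z^k=\frac z{(1-z)^2}\bigl(\Gamma(\alpha_{ij})-1\bigr),\tag{3}$$
where $\Gamma(\gamma)$ is the degree-preserving part of
$$\exp\Bigl(\sum_{k>0}\frac{z^k-1}k\mathfrak p_{-k}(\gamma)\Bigr)\exp\Bigl(\sum_{k>0}\frac{1-z^{-k}}k\mathfrak p_k(\gamma)\Bigr).$$

By localization, the cohomology of $X$ is the direct sum of the spaces
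$$\mathcal F_{\mathbf m}=\mathcal F_{m_1}\otimes\dots\otimes\mathcal F_{m_\ell},\qquad \sum m_r=n.$$
We call $\mathbf m$ a *size vector*.

### Step 1: the contraction to $\operatorname{Sym}^n(S)$

Set all $s_r=0$. Then $D_r*$ acts on $\mathcal F_{\mathbf m}$ by the scalar $\sum_im_i\,\omega_r|_{o_i}$. The restriction $\omega_r|_{o_i}$ takes one value for $i\le r$ and a different value for $i>r$. So this scalar determines $m_1+\dots+m_r$.

The operator $D*$ is the sum of the plane operators on the factors. Its eigenvalues are
$$\sum_r\mathcal E_{\nu^r}(y-r+1),\qquad b=(\nu^1,\dots,\nu^\ell),\quad|\nu^r|=m_r.\tag{4}$$

Let $L_r$ be the Galois extension of $\Bbbk(y)$ generated by the $\mathcal E_\nu(y-r+1)$ with $|\nu|\le n$. By Proposition 3.2, its branch points reduce into the interval $(r-1,r)$. These intervals are disjoint. The intersection of $L_r$ with the compositum of the other fields is therefore everywhere unramified, so it equals $\Bbbk(y)$.

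It follows that the Galois group of $L_1\cdots L_\ell$ is $\prod_r\operatorname{Gal}(L_r/\Bbbk(y))$. By Proposition 3.2, it acts transitively on the multipartitions with a given size vector.

Suppose that two such multipartitions $b,b'$ give the same sum (4). Then, for each $r$, the difference of their $r$-th terms lies in the intersection above, and hence in $\Bbbk(y)$. Conjugate elements have the same trace, so this difference is zero. Thus $b=b'$.

The joint spectrum is therefore simple at $s=0$, and hence for generic $s$. This proves the generation conjecture. It also shows that the joint eigenvalues $E_b$ and their eigenprojections extend from $s=0$ as power series in $s$.

### Step 2: the contraction to $\operatorname{Sym}^n(S_{\{r\}})$

Let $\chi_O=\prod_{b\in O}(E-E_b)$ be a nonconstant factor of $\chi_X$. Its coefficients lie in the integrally closed ring $\mathbb C(z)[s]_{(s)}[y,\lambda]$. Specializing to $s=0$ and using Step 1, we see that membership in $O$ depends only on the size vector.

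Fix $r$ and set $s_j=0$ for all $j\ne r$. The operators $D_j*$ with $j\neq r$ are then classical. Their joint eigenspaces are the blocks obtained by fixing $m_i$ for all $i\ne r,r+1$. Fix a block, put $d=m_r+m_{r+1}$, and let $I\subseteq\{0,\dots,d\}$ be the set of values of $m_r$ that occur in $O$ within this block.

Consider the monic greatest common divisor of the specialized $\chi_O$ and the characteristic polynomial of the block. Its coefficients are again polynomial in $y$. So the sum of the $E_b(D_r)$, over the $b\in O$ in this block, is polynomial in $y$.

By first-order perturbation theory, the coefficient of $s_r$ in that sum is
$$-\sum_{m_r\in I}\operatorname{tr}_{\mathcal F_{\mathbf m}}\sum_kC_{r,r+1,k}z^k,$$
where each trace is taken on the indicated diagonal block. By (3), it follows that $\sum_{m_r\in I}\operatorname{tr}_{\mathcal F_{\mathbf m}}\Gamma(\alpha_r)$ is polynomial in $y$.

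The class $\alpha_r$ localizes at $o_r$ and $o_{r+1}$. Its two components have self-intersections $-\beta$ and $-(2-\beta)$, where
$$\beta=1+\frac1{y-r}.$$
Up to a positive integer that is constant on the block, $\operatorname{tr}_{\mathcal F_{\mathbf m}}\Gamma(\alpha_r)$ therefore equals $\tau_{m_r}(\beta)\,\tau_{m_{r+1}}(2-\beta)$, where
$$\sum_m\tau_m(\beta)Q^m=\prod_k\frac1{1-Q^k}\cdot\exp\Bigl(\beta\sum_k\frac{(z^k-1)(1-z^{-k})}k\,\frac{Q^k}{1-Q^k}\Bigr).$$
This follows from the one-variable identity $\operatorname{tr}_{\mathbb C[x]}(Q^{x\partial}e^{Ax}e^{B\partial})=(1-Q)^{-1}e^{ABQ/(1-Q)}$.

Thus $\sum_{m\in I}\tau_m(\beta)\tau_{d-m}(2-\beta)$ is polynomial both in $y$ and in $1/(y-r)$. It is therefore independent of $\beta$.

The highest power of $z$ in $\tau_m(\beta)$ is $z^m$, with coefficient $(\beta)_m/m!$, where $(\beta)_m$ is the rising factorial. Taking the coefficient of $z^d$, we find that
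$$\sum_{m\in I}\frac{(\beta)_m}{m!}\,\frac{(2-\beta)_{d-m}}{(d-m)!}$$
is constant. At $\beta=1$ it equals $|I|$. At $\beta=0$ it equals $d+1$ if $0\in I$, and $0$ otherwise. So $I$ is either empty or all of $\{0,\dots,d\}$.

The size vectors of $O$ are therefore closed under moving points between adjacent fixed points of $S$. These moves connect all size vectors, so $\chi_O=\chi_X$. This proves part 1.

### Step 3: a single divisor

By part 1, the Galois group acts transitively on the joint eigenvalues. So all eigenvalues of $c_1(\mu)*$ have the same multiplicity.

Let $n\ge2$ and $(\mu,\delta)\ne0$. Suppose that at $s=0$ some $b$ has the same eigenvalue as $b_0=((n),\emptyset,\dots,\emptyset)$. As in Step 1, $\mathcal E_{(n)}(y)-\mathcal E_{\nu^1}(y)\in\Bbbk(y)$. These two elements then have the same degree over $\Bbbk(y)$, so $n$ and $|\nu^1|$ have equally many partitions. Since $n\ge2$, this gives $|\nu^1|=n$, and Step 1 gives $b=b_0$. The common multiplicity is therefore one.

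Now let $n=1$ and $\mu\notin\mathbb C\Lambda_0$, so that $c_1(\mu)\neq0$ in $H^2(S)$. If $\ell=2$, the two classical eigenvalues already differ.

If $\ell\ge3$, restore $\hbar$. By (3), the only nonzero operators $C_{ij,k}$ are $C_{ij,0}=\mathfrak p_{-1}(\alpha_{ij})\mathfrak p_1(\alpha_{ij})$. The diagonal entry at $o_r$ is $-(\alpha_{ij}|_{o_r})^2/e(T_{o_r}S)$. Modulo $\hbar$, this is $1$ if $r\in\{i,j\}$ and $0$ otherwise. Hence
$$E_{o_r}(\mu)\equiv c_1(\mu)|_{o_r}-\hbar\sum_{i<j,\ r\in\{i,j\}}(\mu,\alpha_{ij})\frac{s_i\cdots s_{j-1}}{1-s_i\cdots s_{j-1}}\pmod{\hbar^2}.$$
Equality for $r\ne r'$ would force $(\mu,\alpha_{ij})=0$ whenever $\{i,j\}$ contains exactly one of $r,r'$. These roots span $H_2(S)$, which is a contradiction. This completes the proof of Theorem A. ∎

## 5. Arbitrary framing

From now on $\theta=+$, and $E_p$ denotes the eigenvalue of $M_\lambda$. Put
$$F=\mathbb C(t_1,t_2,q),\qquad \partial_\mu q^\alpha=(\mu,\alpha)q^\alpha,\qquad \phi_\alpha=(\lambda,\alpha)\frac{q^\alpha}{(1-q^\alpha)^2}=-\phi_{-\alpha}.$$
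The $\phi_\alpha$ with $\alpha>0$ are linearly independent, as their lowest terms show. By (Q1),
$$\partial_\mu M_\lambda=-\hbar\sum_{\alpha>0}\phi_\alpha\,(\mu,\alpha)\,C_\alpha=\partial_\lambda M_\mu.\tag{5}$$

**Corollary 5.1.** *Consider $\mathfrak M_+(v,\Lambda_c)$ with framing weight zero. Write $v=v^\circ+n\delta$, where $v^\circ$ is the dimension vector of an $\ell$-core. The joint eigenvalues $E_b$ are distinct and are all conjugate over $F$. The map $b\mapsto\partial_\mu E_b$ is injective if $n\ne1$ and $(\mu,\delta)\ne0$, or if $n=1$ and $\mu\notin\mathbb C(\Lambda_c-\mathsf Cv)$.*

*Proof.* The case $n=0$ is trivial. Otherwise, the Weyl group and a rotation carry $(v,\Lambda_c)$ to $(n\delta,\Lambda_0)$. Theorem A gives the first assertion, and shows that the $E_b(\mu)$ are distinct under the stated conditions.

By (5), $\partial_\mu E_b(\lambda)=\partial_\lambda E_b(\mu)$. So if $\partial_\mu E_b=\partial_\mu E_{b'}$, then $E_b(\mu)-E_{b'}(\mu)$ is independent of $q$ and lies in $F$. The two terms are conjugate over $F$, so they are equal. Hence $b=b'$. ∎

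By (Q1) and (Q2), on $\bigotimes_jH(\Lambda_{c_j})$ we have
$$M_\lambda=\sum_ja_j(\lambda,v_j)+\sum_jM_\lambda^{(j)}-\hbar\sum_{i<j}\sum_\alpha\frac{(\lambda,\alpha)}{1-q^\alpha}\,\Omega^{ij}_\alpha.\tag{6}$$
The last sum runs over all roots, positive and negative. Here $v_j$ is the dimension vector of the $j$-th factor, and $M_\lambda^{(j)}$ is its operator with framing weight zero.

We will expand the eigenvalues of (6) in two ways, using the following lemma.

**Lemma 5.2.** *Let $A_0$ be diagonal with entries $d_p$. Suppose that $A_0+\epsilon A_1$ has a formal eigenvector $|p\rangle+O(\epsilon)$ for every $p$. Then the corresponding eigenvalue is*
$$d_p+\epsilon(A_1)_{pp}+\epsilon^2\sum_{p':\,d_{p'}\ne d_p}\frac{(A_1)_{pp'}(A_1)_{p'p}}{d_p-d_{p'}}+O(\epsilon^3).$$

*Proof.* Normalize the $p$-th coordinate of the eigenvector to $1$, and let $g_{p'}$ be its first-order coordinates. At order $\epsilon$ we get $(A_1)_{p'p}=(d_p-d_{p'})g_{p'}$ for $p'\ne p$. In particular, the entries of $A_1$ between distinct indices with equal $d$ vanish. The second-order term of the eigenvalue is $\sum_{p'\ne p}(A_1)_{pp'}g_{p'}$, which gives the formula. ∎

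For a fixed point $p=(b_j)$, put $\mu_j=\Lambda_{c_j}-\mathsf Cv_j$. Write $v_j=v_j^\circ+n_j\delta$ as in Corollary 5.1.

**Proposition 5.3.** *After the substitution $a_j\mapsto a_j/\epsilon$,*
$$E_p=\frac1\epsilon\sum_ja_j(\lambda,v_j)+\sum_jE_{b_j}+\epsilon\hbar\sum_{i<j}\frac{G_{ij}}{a_i-a_j}+O(\epsilon^2),\qquad G_{ij}=\partial_{\mu_i}E_{b_j}-\partial_{\mu_j}E_{b_i}.$$

*Proof.* We first construct eigenvectors that are regular at $\epsilon=0$. By (Q4), the operators $\mathsf T_c(u+a_j/\epsilon)$ are power series in $\epsilon$ and $q$. At $\epsilon=0$ they become the transfer matrices of the $j$-th factor alone. A generic linear combination of them, over all $c$ and $j$, therefore has simple spectrum at $\epsilon=q=0$.

By Hensel's lemma, this combination has an eigenbasis that is a power series in $\epsilon$ and $q$. This basis also diagonalizes $M_\lambda$. At $q=0$ it is the fixed point basis up to scale, so its eigenvalues are the $E_p$. At $\epsilon=0$ it is the tensor product of the eigenbases of the factors.

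Apply Lemma 5.2 to $\epsilon M_\lambda$ in this product basis. The first two terms follow from (6). The operator $\Omega^{ij}_\alpha$ lowers the leading eigenvalue by $(a_i-a_j)(\lambda,\alpha)$. So the coefficient of $\epsilon$ in $E_p$ is
$$\hbar^2\sum_{i<j}\frac1{a_i-a_j}\sum_{\alpha>0}\phi_\alpha\,\bigl[\Omega^{ij}_{-\alpha},\Omega^{ij}_\alpha\bigr]_{pp}.$$
By (1), the commutator equals $(\mu_j,\alpha)C^{(i)}_\alpha-(\mu_i,\alpha)C^{(j)}_\alpha$. The derivative of an eigenvalue is the corresponding diagonal entry of the derivative of the operator. So (5) gives the stated formula. ∎

Put $\mu=\sum\mu_j=w-\mathsf Cv$, so that $(\mu,\delta)=N\ne0$. By Proposition 5.3, $E_p$ determines every $v_j$, the sum $\sum_iE_{b_i}$ and every $G_{ij}$. It therefore determines
$$\partial_\mu E_{b_j}=\sum_iG_{ij}+\partial_{\mu_j}\sum_iE_{b_i}.\tag{7}$$

**Proposition 5.4.** *Suppose that $E_p=E_{p'}$ with $p\ne p'$. Then $v_j=v_j'$ for all $j$, we have $b_j=b_j'$ whenever $n_j\ne1$, and all the $\mu_j$ are equal.*

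*Proof.* We have just seen that $v_j=v_j'$. By (7) and Corollary 5.1, $b_j\ne b_j'$ forces $n_j=1$ and $\mu_j=\mu/N$.

Choose $i$ with $b_i\ne b_i'$. For any $j$ with $b_j=b_j'$, the equality of the $G_{ij}$ gives $\partial_{\mu_j}E_{b_i}=\partial_{\mu_j}E_{b_i'}$. By Corollary 5.1, $\mu_j\in\mathbb C\mu_i$. Both pair to $1$ with $\delta$, so $\mu_j=\mu_i$. ∎

Suppose that all the $\mu_j$ are equal. The homomorphism $\Lambda_i\mapsto i\in\mathbb Z/\ell$ kills the image of $\mathsf C$, so all the $c_j$ are equal. The $v_j$ then differ by multiples of $\delta$. Thus $w=N\Lambda_c$ and $v=Nv^\circ+n\delta$ for some $n\geq0$.

Every other pair $(v,w)$ therefore has simple spectrum. After applying the Weyl group and a rotation, it remains to treat $w=N\Lambda_0$ and $v=n\delta$.

## 6. The case $w=N\Lambda_0$, $v=n\delta$

Let $\Sigma$ be the set of fixed points whose eigenvalue is multiple. By Proposition 5.4, every $p\in\Sigma$ has $v_j=n_j\delta$ for all $j$. The polynomial
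$$\chi_\Sigma=\prod_{p\in\Sigma}(E-E_p)$$
is the product, with multiplicities, of the repeated irreducible factors of $\det(E-M_\lambda)$. So its coefficients lie in $\mathbb C(q)[t,\hbar,a,\lambda]$.

### The expansion in $\hbar$

In the stable basis, $M_\lambda=\operatorname{diag}(d_p)+\hbar A_1$, with $A_1$ independent of the equivariant parameters. The rescaled idempotents are eigenvectors of the form $|p\rangle+O(\hbar)$, so Lemma 5.2 applies.

An intermediate state that differs from $p$ in only one factor contributes a term independent of $a$. By (6) and (Q3), every other contributing state is obtained by moving a bead $x\to x'$ in $b_i$ and a bead $x'+k\ell\to x+k\ell$ in $b_j$. For this state, with $\alpha=\alpha(x,x')$,
$$d_p-d_{p'}=(\lambda,\alpha)(a_i-a_j-k\ell t),\qquad (A_1)_{pp'}(A_1)_{p'p}=(\lambda,\alpha)\phi_\alpha .$$
Hence
$$[\hbar^2]E_p=\sum_{i<j}\sum_k\frac{\rho_k(b_i,b_j)}{a_i-a_j-k\ell t}+(\text{terms independent of }a),\tag{8}$$
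where
$$\rho_k(b,b')=\sum_{x\in b\setminus(b'-k\ell)}\ \ \sum_{x'\in(b'-k\ell)\setminus b}\phi_{\alpha(x,x')}=-\rho_{-k}(b',b).$$
In particular, $E_p$ determines every $\rho_k(b_i,b_j)$ with $i\ne j$.

The partitions of dimension vector $\delta$ are the $\ell$ hooks
$$\eta_r=(\mathbb Z_{\le0}\setminus\{r-\ell\})\cup\{r\},\qquad1\le r\le\ell .$$

### Step 1: every $p\in\Sigma$ has all $n_j\le1$

Suppose that some $p\in\Sigma$ has $n_j=m\ge2$. Let $g=\mathbb Z_{<0}\cup\{m\ell\}$ be the one-row partition of dimension vector $m\delta$.

We first show that we may assume $b_j=g$. By Corollary 5.1, some automorphism $\sigma$ of $\overline F/F$ sends $E_{b_j}$ to $E_g$. Extend $\sigma$ to an automorphism of $\overline{F(a,\lambda)}$ over $F(a,\lambda)$. Acting on the coefficients of Puiseux series in $\epsilon$, it permutes the roots of $\chi_\Sigma$. So $\sigma E_p=E_{\tilde p}$ for some $\tilde p\in\Sigma$.

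The automorphism $\sigma$ commutes with differentiation in $q$. Proposition 5.3 and (7) therefore give $\tilde v_j=v_j$ and $\partial_\mu E_{\tilde b_j}=\partial_\mu E_g$. By Corollary 5.1, $\tilde b_j=g$. Replace $p$ by $\tilde p$.

Choose $p'\ne p$ with $E_{p'}=E_p$. By Proposition 5.4, $b_j'=g$, and for some $i$ we have $b_i=\eta_r$ and $b_i'=\eta_{r'}$ with $r\ne r'$. Now
$$g-(m-1)\ell=\mathbb Z_{<-(m-1)\ell}\cup\{\ell\}.$$
If $r=\ell$, this set is contained in $\eta_r$, so $\rho_{m-1}(\eta_r,g)=0$. If $r<\ell$, its only element outside $\eta_r$ is $\ell$. In that case
$$\rho_{m-1}(\eta_r,g)=-\sum_x\phi_{\alpha(\ell,x)},$$
where $x$ runs over a finite set with maximum $r$. The lowest term of this series has degree $\ell-r$ in $q$.

So $\rho_{m-1}(\eta_r,g)$ determines $r$. By (8), this contradicts $E_p=E_{p'}$.

### Step 2: the hooks in $p\in\Sigma$ are pairwise distinct

By Step 1, a point $p\in\Sigma$ is given by an $n$-element set $J\subseteq\{1,\dots,N\}$ and labels $r_j$ for $j\in J$. Here $b_j=\eta_{r_j}$ for $j\in J$, and the other $b_j$ are empty. By (2),
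$$d_p=(\lambda,\delta)\sum_{j\in J}a_j+t\sum_{c=1}^{\ell-1}\lambda_c\bigl(nc-\ell\,\#\{j:r_j\le c\}\bigr).\tag{9}$$
So $E_p$ determines $J$ and the multiset of labels.

If $b$ and $b'$ are each empty or one of the hooks $\eta_r$, then $b'-\ell\subseteq b$ unless $b=b'=\eta_r$ for some $r$. So $\rho_1(b,b')=0$ except in that case. There $(b'-\ell)\setminus b=\{r-\ell\}$, the terms $\phi_{\pm\delta}$ cancel, and
$$\rho_1(\eta_r,\eta_r)=\Phi_r:=\sum_{1\le r'\le\ell,\ r'\ne r}\phi_{\alpha(r',r)}.$$
For any constants $k_r$ we have $\sum_rk_r\Phi_r=\sum_{r<r'}(k_r-k_{r'})\phi_{\alpha(r',r)}$. Hence
$$\sum_rk_r\Phi_r=0\iff k_1=\dots=k_\ell.\tag{10}$$

In particular, the $\Phi_r$ are nonzero and distinct. By (8), two points of $\Sigma$ with the same eigenvalue therefore agree at every $j$ whose label is repeated. Consequently, every $p\in\Sigma$ has a label that occurs exactly once.

Suppose now that $p\in\Sigma$ has $r_i=r_j$ with $i<j$. The coefficient of $\hbar^2$ in $\chi_\Sigma$ has no pole along $a_i-a_j=\ell t$. Taking its residue there and using (8), we obtain
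$$\sum_{\tilde p\in\Sigma}\frac{\rho_1(\tilde b_i,\tilde b_j)}{E-\bar d_{\tilde p}}=0,$$
where $\bar d$ is the restriction of $d$ to this hyperplane. Only points with $i,j\in\tilde J$ contribute. For these, (9) shows that $\bar d_{\tilde p}$ still determines $\tilde J$ and the multiset of labels.

The residue at $E=\bar d_p$ now gives $\sum_rk_r\Phi_r=0$. Here $k_r$ counts the $\tilde p\in\Sigma$ that have the same $J$ and the same multiset of labels as $p$, and satisfy $\tilde r_i=\tilde r_j=r$. We have $k_{r_i}>0$, whereas $k_r=0$ for a label $r$ that occurs exactly once in $p$. This contradicts (10).

Thus each $p\in\Sigma$ is a bijection from $J$ to an $n$-element set $R\subseteq\{1,\dots,\ell\}$, and $E_p$ determines $(J,R)$. In particular, $\Sigma$ is empty unless $2\le n\le\min(\ell,N)$.

### Step 3: the $n!$ bijections $J\to R$ have the same eigenvalue

In $H(\Lambda_0)$, let $|0\rangle$ be the vacuum. It is killed by $Y(k)$ for all $Y\in\mathfrak{gl}_\ell$ and $k\ge0$. Let $U$ be the component of dimension vector $\delta$. It consists of the vectors $h(-1)|0\rangle$ with $h$ diagonal, and $e_{rr}(-1)|0\rangle=\pm|\eta_r\rangle$.

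Let $Z_J$ be the space of antisymmetric tensors in $U^{\otimes J}$, with the vacuum in the other factors. Put $Z=\bigoplus_{|J|=n}Z_J$. We claim that $M_\lambda$ preserves $Z$.

The first sum in (6) is a scalar on each $Z_J$. The second sum applies the same operator to each copy of $U$, so it preserves $Z_J$. For the operators $\Omega^{ij}_\alpha$ there are three cases.

* Let $\alpha$ be a root of $\mathfrak{gl}_\ell$, so that $\Omega_\alpha=e_{rr'}(0)\otimes e_{r'r}(0)$. This vanishes if either factor is the vacuum. It sends $h(-1)|0\rangle\otimes h'(-1)|0\rangle$ to $\alpha(h)\alpha(h')$ times a fixed vector, so it kills antisymmetric tensors.

* Let $\alpha=\pm\delta$. Up to the order of the factors, $\Omega_\alpha=\sum_re_{rr}(1)\otimes e_{rr}(-1)$. This kills $|0\rangle\otimes\zeta$ and sends $h(-1)|0\rangle\otimes\zeta$ to $|0\rangle\otimes h(-1)\zeta$. The operators $h(-1)$ commute, so it kills antisymmetric tensors in $U\otimes U$. On $U\otimes|0\rangle$ it exchanges the two factors, and so it maps $Z_J$ to another summand $Z_{J'}$.

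* For every other root, one factor in each term of $\Omega_\alpha$ is either $e_{rr'}(k)$ with $r\ne r'$ and $k\ge1$, or $e_{rr}(k)$ with $k\ge2$. These operators kill both $|0\rangle$ and $U$.

This proves the claim. The space $Z$ has the basis
$$\Psi_{J,R}=\sum_{p:\,J\xrightarrow{\sim}R}\operatorname{sgn}(p)\,|p\rangle .$$
At $\hbar=0$ these are eigenvectors, and their eigenvalues (9) are pairwise distinct. By Hensel's lemma, $M_\lambda$ has an eigenvector $\Psi_{J,R}+O(\hbar)$ in $Z$.

Expand this vector in the eigenbasis $|p\rangle+O(\hbar)$. Each of the $n!$ bijections $p:J\to R$ occurs with coefficient $\pm1+O(\hbar)\ne0$. Their eigenvalues therefore coincide.

There are $\binom Nn\binom\ell n$ pairs $(J,R)$. Together with Step 2 and §5, this proves Theorem B. ∎

**Remark.** The smallest exception can also be seen geometrically, without the Yangian formulas. Take $\ell=2$, $v=(2,2)$ and $w=(2,0)$. Then $X$ is an eight-dimensional Hamiltonian reduction by $GL(V_0)$ of
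$$T^*\mathrm{Gr}(2,V_0\otimes\mathbb C^2)\times T^*\mathrm{Hom}(W,V_0).$$
The space $V_0\otimes\mathbb C^2$ has a canonical symmetric form with values in $\det V_0\otimes\det\mathbb C^2$. Taking orthogonal complements commutes with $GL(V_0)\times T$ and preserves the equivariant line bundles $\det V_0$ and $\det V_1$. It therefore induces an automorphism of quantum cohomology that fixes every tautological divisor.

This automorphism is not the identity. It exchanges the two fixed points with $V_0=W$ at which $V_1$ has weights $\{a_1+t_1,\,a_2+t_2\}$ and $\{a_1+t_2,\,a_2+t_1\}$. These form the single degenerate pair given by Theorem B.
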